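\documentclass[a4paper,final]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\hdim}{dim_{\mathsf{H}}}
\DeclareMathOperator{\dist}{dist}

\title{Convex curves and their centers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Convex curves, maximal operators, Fourier decay, Hausdorff dimension, polygons}
\subjclass[2020]{Primary: 42B25, 28A78; Secondary: 52A10, 28A80}

\begin{document}

\begin{abstract}
We determine how curved a convex curve must be for the circle theorems of Bourgain and Marstrand to hold, with no smoothness assumed. Let $\Gamma\subset\R^2$ be a convex curve whose arc length has Fourier decay of order $a>0$. If $a>\frac16$, then the maximal operator over the dilates of $\Gamma$ is bounded on $L^p$ for large $p$. For every $a<\frac16$ there is such a curve whose maximal operator is unbounded for all finite $p$. Moreover, a set containing a dilate of $\Gamma$ around every point of $[0,1]^2$ has Hausdorff dimension at least $\min(2,\frac53+2a)$, and this is sharp for every $a$. For polygons with $N$ evenly spread sides, the corresponding transition at resolution $\de$ takes place at $N\approx\de^{-1/6}$.
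\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Introduction}

Bourgain \cite{Bourgain} and Marstrand \cite{Marstrand} showed that a planar set containing a circle around every point cannot be Lebesgue null, and Bourgain obtained this from $L^p$ bounds for the circular maximal operator. For squares the opposite happens. Keleti, Nagy and Shmerkin \cite{KNS} found a closed set of Hausdorff dimension $1$ containing an axes-parallel square around every point, and observed that the same can be done for any polygon. The aim of this paper is to locate the border between these two behaviors among convex curves.

By a \emph{convex curve} we mean the boundary $\Gamma$ of a compact convex subset of $\R^2$ with nonempty interior. A \emph{copy of $\Gamma$ centered at $x$} is a set $x+r\Gamma$ with $r>0$. Let $\mu_\Gamma$ be arc length on $\Gamma$, and for continuous $f$ put
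\[
M_\Gamma f(x)=\sup_{r>0}\int|f(x+ry)|\,d\mu_\Gamma(y).
\]
We say that $\Gamma$ has \emph{decay $a$} if
\[
|\widehat{\mu_\Gamma}(\xi)|\le C|\xi|^{-a}\qquad(\xi\ne0).
\]
The circle has decay $\frac12$, which is the largest possible, while polygons have no positive decay. In geometric terms, decay $a$ means that the tangent turns by $\gtrsim s^{1/a-1}$ along every arc of length $s$ (Lemma \ref{l:decay}).

A long line of work, going back to Stein, asks to what extent Fourier decay governs maximal operators; see \cite{IS} and \cite[Chapter XI]{Stein}. For $C^\infty$ convex curves any positive decay forces finite type, and then $M_\Gamma$ is bounded on $L^p$ for large $p$; the sharp ranges are due to Iosevich \cite{Iosevich}. For arbitrary compactly supported measures, Rubio de Francia \cite{RdF} proved that decay $a>\frac12$ suffices, but this never applies to a plane curve. One might therefore guess that the threshold for general convex curves is $0$, or else $\frac12$. It turns out to be $\frac16$.

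\subsection{Statement of main results}

Our first result concerns the maximal operator.

\begin{theorem}\label{t:maximal}
Let $\Gamma$ be a convex curve with decay $a>\frac16$. Then there is $p_0<\infty$ such that $M_\Gamma$ is bounded on $L^p(\R^2)$ for all $p>p_0$.

Conversely, for each $a\in(0,\frac16)$ there is a convex curve $\Gamma$ with decay $a$ such that $M_\Gamma$ is unbounded on $L^p(\R^2)$ for every $p<\infty$.
\end{theorem}

Below the threshold we can say exactly how small the unions of copies may be.

\begin{theorem}\label{t:dimension}
Let $\Gamma$ be a convex curve with decay $a>0$. Suppose that $B\subset\R^2$ contains a copy of $\Gamma$ centered at every point of a set of positive measure. Then:
\begin{enumerate}[(a)]
\item $\hdim B\ge\min(2,\frac53+2a)$.
\item If $a>\frac16$, then $B$ has positive outer Lebesgue measure.
\end{enumerate}
Conversely, for each $a\in(0,\frac16]$ there are a convex curve $\Gamma$ with decay $a$ and a compact set $B$ with $\hdim B=\frac53+2a$ that contains a copy of $\Gamma$ centered at every point of $[0,1]^2$.
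\end{theorem}

So the least Hausdorff dimension jumps from $1$ to more than $\frac53$ as soon as there is any decay. The number $\frac53$ has appeared before as the least \emph{packing} dimension for triangles \cite{KNS,CKVW}. The packing and box dimension problem for a fixed general polygon is tied to the arithmetic Kakeya conjecture \cite{CKVW}, and we do not solve it here. We do obtain a sharp answer when the number of sides grows with the resolution.

Fix a large constant $K$. Call a convex polygon \emph{$N$-round} if it lies in $B(0,K)$, surrounds a disc of radius $1/K$, has sides of length at most $K/N$, and has exterior angles at least $1/(KN)$. Regular $N$-gons are examples. We write $B_\de$ for the open $\de$-neighborhood of $B$.

\begin{theorem}\label{t:polygons}
Let $a\in(0,\frac16]$, $\eps>0$, $\de\in(0,1)$ and $N\ge\de^{-a}$, and let $P$ be an $N$-round polygon. If for every $x\in[0,1]^2$ the set $B$ contains $x+rP$ for some $r\in[1,2]$, then
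\[
|B_\de|\ge c(a,\eps,K)\,\de^{\frac13-2a+\eps}.
\]
Conversely, for each $N\ge2$ there is an $N$-round polygon for which, for every $\de$, some such $B$ satisfies $|B_\de|\le CN^2\de^{1/3}\log N$.
\end{theorem}

Thus a regular $N$-gon obeys the Bourgain--Marstrand theorem at scale $\de$, up to a factor $\de^\eps$, once $N\ge\de^{-1/6}$. It does not come within distance $\de$ of a circle until $N\approx\de^{-1/2}$.

The table shows the worst case among convex curves with decay $a$. Its first row is from \cite{KNS}.

\medskip
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
Decay & least $\hdim B$ & $|B|>0$ & $M_\Gamma$ bounded for some $p<\infty$\\
\hline
$a=0$ & $1$ & no & no\\
$0<a<\frac16$ & $\frac53+2a$ & no & no\\
$a=\frac16$ & $2$ & open & open\\
$a>\frac16$ & $2$ & yes & yes\\
\hline
\end{tabular}
\end{center}

\subsection{Structure of the paper}

Section \ref{s:prelim} contains two standard lemmas. In Section \ref{s:main} we prove the Main Lemma, which bounds the number of copies of $\Gamma$ that are tangent to a typical copy. The positive parts of the three theorems are deduced from it in Section \ref{s:estimates}. The examples are built in Section \ref{s:constructions}, which can be read right after Lemma \ref{l:decay}. Section \ref{s:remarks} lists some open questions.

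Several ideas are borrowed. Reducing a multiscale problem to one about Lipschitz functions follows Keleti and Shmerkin \cite{KS}. Limiting submodular functions of three scale parameters were used for point-line incidences by Cohen, Pohoata and Zakharov \cite{CPZ}; see also \cite{OS,CSWZ} for recent multiscale work on projections in fractal sets of directions. The splitting of a measure into a part small in $L^1$ and a part controlled in $L^2$ is modeled on Guth, Iosevich, Ou and Wang \cite{GIOW}. Our examples combine curves in the spirit of Jarn\'{\i}k \cite{Jarnik} with lattices as in Kaufman and Mattila \cite{KM}. The main new step is the comparison argument of Section \ref{ss:growth}, which produces the exact exponent.

\section{Preliminaries}\label{s:prelim}

We write $A\lesssim B$ if $A\le CB$, where $C$ depends only on parameters regarded as fixed. Lebesgue measure is denoted by $|\cdot|$, and on the line also by $\cL$. The \emph{turning} of an arc of a convex curve is the total angle through which its tangent rotates, corners included.

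\begin{lemma}\label{l:decay}
Let $0<a\le\frac12$. A convex curve has decay $a$ if and only if every arc of length $s$ has turning $\gtrsim s^{1/a-1}$.
\end{lemma}

\begin{proof}
Assume decay $a$. A strip of width $h$ with unit normal $e$ has $\mu_\Gamma$-measure $\lesssim h\int_{|t|\le1/h}|\widehat{\mu_\Gamma}(te)|\,dt\lesssim h^a$. An arc of length $s$ and turning $\tau$ lies in a strip of width $O(s\tau)$. So $s\lesssim(s\tau)^a$, as required.

Conversely, let $\xi=te$ with $t\ge1$, $|e|=1$, and let $T$ be the unit tangent. The set where $|T\cdot e|\le t^{a-1}$ consists of $O(1)$ arcs whose interiors have turning $O(t^{a-1})$, so it has length $O(t^{-a})$. The rest of $\Gamma$ splits into $O(1)$ arcs on which $T\cdot e$ is monotone and of one sign. By van der Corput's lemma, these contribute $O(1/(t\cdot t^{a-1}))=O(t^{-a})$ to $\widehat{\mu_\Gamma}(\xi)$.
\end{proof}

The next lemma is all the projection theory we need. Its second assertion is a discretized form of Falconer's exceptional set estimate \cite{Falconer}. Put $\pi_c(X,Y)=X+cY$.

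\begin{lemma}\label{l:proj}
Let $\beta,\beta'\in[0,1]$ and $\alpha\in(0,1]$. Suppose that for every $\eta>0$ there are arbitrarily small $\Delta>0$ for which the following exist: measures $\mu$ on $\R^2$ and $\lambda$ on $\R$, of mass at most $1$ and supported within $\Delta^{-\eta}$ of the origin, and a set $G$ with $(\mu\times\lambda)(G)\ge\Delta^\eta$, such that for all $(q,c)\in G$ and $s\in[\Delta,1]$,
\begin{gather*}
\mu(B(q,s))\le\Delta^{-\eta}s^{\beta+\beta'},\qquad\lambda(B(c,s))\le\Delta^{-\eta}s^\alpha,\\
\mu\{q':|\pi_c(q'-q)|\le\Delta\}\ge\Delta^{\beta+\eta}.
\end{gather*}
Then $\beta'\le\beta$. Moreover, $\beta=1$ or $\beta'\le1-\alpha$.
\end{lemma}

\begin{proof}
Write $A\lessapprox B$ for $A\le\Delta^{-O_\alpha(\eta)}B$. Let $\mu',\lambda'$ be the restrictions of $\mu,\lambda$ to the points at which the respective bounds for balls hold. Up to a constant, $\mu'$ and $\lambda'$ obey these bounds at every center. Let $G_c=\{q:(q,c)\in G\}$. By the last hypothesis, $\pi_c(G_c)$ is covered by $\lessapprox\Delta^{-\beta}$ intervals of length $\Delta$.

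By Cauchy--Schwarz, $\iint\mu'(G_c\cap G_{c'})\,d\lambda'(c)\,d\lambda'(c')\ge\Delta^{2\eta}$. Pairs with $|c-c'|\le\Delta^{4\eta/\alpha}$ contribute $O(\Delta^{3\eta})$. So there are $c,c'$ with $|c-c'|\gtrapprox1$ and $\mu'(G_c\cap G_{c'})\gtrapprox1$. The set $G_c\cap G_{c'}$ is covered by $\lessapprox\Delta^{-2\beta}$ discs of radius $\Delta$. Hence $1\lessapprox\Delta^{\beta'-\beta}$, and letting $\eta\to0$ gives $\beta'\le\beta$.

Next, $\mu'(G_c)\gtrapprox1$ for a set of $c$ of $\lambda'$-measure $\gtrapprox1$. For these $c$, Cauchy--Schwarz gives $(\mu'\times\mu')\{|\pi_c(q-q')|\le\Delta\}\gtrapprox\Delta^\beta$. By Plancherel's theorem,
\begin{equation}\label{e:falconer}
\Delta^{\beta-1}\lessapprox\int\!\!\int_{|\rho|\le1/\Delta}|\widehat{\mu'}(\rho,c\rho)|^2\,d\rho\,d\lambda'(c).
\end{equation}
Let $1\le R\le1/\Delta$. The image of $1_{R\le|\rho|\le2R}\,d\rho\,d\lambda'(c)$ under $(\rho,c)\mapsto(\rho,c\rho)$ is supported in $|\xi|\lessapprox R$, and gives each unit disc mass $\lessapprox R^{-\alpha}$. Since $\mu'$ lives in a disc of radius $\lessapprox1$, the function $|\widehat{\mu'}|^2$ is $\lessapprox$ its convolution with $(1+|\xi|)^{-20}$. So this range of $\rho$ contributes to \eqref{e:falconer} an amount
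\[
\lessapprox R^{-\alpha}\int|\widehat{\mu'}(\xi)|^2(1+|\xi|/R)^{-10}\,d\xi\lessapprox R^{2-\alpha-\beta-\beta'}.
\]
Summing over dyadic $R$ gives $\Delta^{\beta-1}\lessapprox1+\Delta^{\alpha+\beta+\beta'-2}$, and the second assertion follows.
\end{proof}

\section{The Main Lemma}\label{s:main}

\subsection{Statement}

Fix $a\in(0,\frac13]$ and $K\ge1$. Let $I\subset[-K,K]$ be an interval of length $1$. Let $\phi$ be convex on the $2$-neighborhood of $I$, with $|\phi|,|\phi'|\le K$ there. Here $\phi'$ is the right derivative, and $\kappa$ will denote the measure $\phi''$. We call $\phi$ \emph{admissible at scale $\de$} if
\begin{equation}\label{e:admissible}
\kappa([u-s,u+s])\ge K^{-1}s^{1/a-1}\qquad(u\in I,\ K\de^a\le s\le1).
\end{equation}
Let $S$ be a Borel subset of a unit square, and let $r:S\to[1,2]$ be Borel. Let $\nu$ be the image of Lebesgue measure on $S$ under $x\mapsto(x,r(x))\in\R^3$. For $u\in I$ define linear forms in $p=(x_1,x_2,r)$ by
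\[
W_u(p)=x_1+ru,\qquad Z_u(p)=x_2+r\phi(u)-\phi'(u)W_u(p).
\]
On the copy of the graph of $\phi$ with parameters $p$, the point corresponding to $u$ has abscissa $W_u(p)$, and the tangent line there has intercept $Z_u(p)$.

Given $\eps>0$ and $C_0\ge1$, call $(p,u)\in\R^3\times I$ \emph{heavy} if there is $L\in(0,1]$ with $L\,\kappa([u-L,u+L])\ge\de$ and
\[
\nu\{q:|Z_u(q-p)|\le C_0\de,\ |W_u(q-p)|\le C_0L\}>L\,\de^{\frac23+a-\eps}.
\]

\begin{lemma}[Main Lemma]\label{l:main}
There are $\eta,\de_0>0$, depending only on $a,K,\eps,C_0$, with the following property. If $\de<\de_0$ and $\phi$ is admissible at scale $\de$, then the heavy pairs have $\nu\times\cL$-measure at most $\de^\eta|S|$.
\end{lemma}

The proof occupies the rest of this section. Suppose the lemma fails. Then there is a sequence of data $\de,I,\phi,S,r$ with $\de\to0$ and $\PP(\text{heavy})\ge\de^{o(1)}$, where $\PP=|S|^{-1}\nu\times\cL|_I$. We suppress the index of the sequence. The existence of a heavy pair forces $L\gtrsim\de$, and hence $|S|\ge\de^3$.

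\subsection{Passing to the limit}

For $v=(z,w,t)\in\R^3$ consider the box
\[
Q_u(p;v)=\{q:|Z_u(q-p)|\le\de^z,\ |W_u(q-p)|\le\de^w,\ |r(q-p)|\le\de^t\},
\]
where $r(\cdot)$ now denotes the third coordinate. We order $\R^3$ coordinatewise. Let $\tilde\kappa=\kappa+\de^2\cL$.

\begin{lemma}\label{l:limit}
After passing to a subsequence, there are sets $\Omega$ of heavy pairs with $\PP(\Omega)\ge\de^{o(1)}$, and functions $\Psi:\R^3\to[0,\infty)$ and $\theta:(0,\infty)\to[0,\infty)$, such that uniformly for $(p,u)\in\Omega$,
\begin{equation}\label{e:limit}
\nu(Q_u(p;v))=\de^{\Psi(v)+o(1)},\qquad\tilde\kappa([u-\de^l,u+\de^l])=\de^{\theta(l)+o(1)}.
\end{equation}
The first relation holds locally uniformly in $v$, and the second at every continuity point $l$ of $\theta$. Moreover:
\begin{enumerate}[(i)]
\item $0\le\Psi(v')-\Psi(v)\le\|v'-v\|_1$ whenever $v\le v'$;
\item $\Psi(v\vee v')+\Psi(v\wedge v')\le\Psi(v)+\Psi(v')$;
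\item $\Psi(t,t,t)\ge2t$ for all $t\in\R$;
\item $\theta(l')-\theta(l)\ge l'-l$ for $l<l'$, and $l+\theta(l)\le l/a$ for $l<a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $u$ and use the coordinates $(Z_u,W_u,r)$. Let $D(p;v)\subset Q_u(p;v)$ be the dyadic box containing $p$ whose sides are the largest powers of $2$ not exceeding $\de^z,\de^w,\de^t$. Summing over dyadic boxes gives
\begin{gather}
\int\frac{\nu(Q_u(p;v))}{\nu(D(p;v'))}\,d\nu(p)\lesssim\de^{-\|v'-v\|_1}|S|\qquad(v\le v'),\label{e:m1}\\
\int\frac{\nu(D(p;v))\,\nu(D(p;v'))}{\nu(D(p;v\vee v'))\,\nu(D(p;v\wedge v'))}\,d\nu(p)\le|S|.\label{e:m2}
\end{gather}
For \eqref{e:m2}, note that a box of type $v\vee v'$ is the intersection of a box of type $v$ and one of type $v'$, both lying in one box of type $v\wedge v'$. Similarly, splitting $I$ into intervals of length about $\de^l/2$ gives
\begin{equation}\label{e:m3}
\int_I\frac{\tilde\kappa([u-\de^{l'},u+\de^{l'}])}{\tilde\kappa([u-\de^l,u+\de^l])}\,du\lesssim\de^{l'-l}\qquad(0<l<l').
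\end{equation}

Apply \eqref{e:m1} with $v=(-1,-1,-1)$, for which $\nu(Q_u(p;v))=|S|\ge\de^3$. It shows that for each fixed $v'$, the exponent $\log_\de\nu(Q_u(p;v'))$ is bounded outside a set of probability $O(\de)$. The exponents for $\tilde\kappa$ are bounded everywhere. Enumerate the rational $v$ and $l$, and pigeonhole the first $k$ exponents to accuracy $1/k$, with $k\to\infty$ slowly enough. A diagonal subsequence gives $\Omega$ and \eqref{e:limit} for rational parameters.

By Markov's inequality, for each $\eta>0$ the integrands in \eqref{e:m1}--\eqref{e:m3} exceed $\de^{-\eta}$ times the stated bounds for their means only with probability $O(\de^\eta)$. This is eventually much smaller than $\PP(\Omega)$, so these bounds hold at some points of $\Omega$. The case $v=v'$ of \eqref{e:m1} lets us replace $D$ by $Q_u$ there. We obtain (i), (ii) and the first part of (iv) for rational parameters.

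The projection of $Q_u(p;t,t,t)$ to the $x$-plane has diameter $O(\de^t)$, which gives (iii). The rest of (iv) follows from \eqref{e:admissible}. Finally, extend $\Psi$ by continuity and replace $\theta$ by its right limits. Then \eqref{e:limit} extends as claimed, by monotonicity.
\end{proof}

We use (ii) in the following form: \emph{a difference quotient of $\Psi$ in one variable is a nonincreasing function of the other two}.

Define $\ell(0)=0$ and
\[
\ell(h)=\sup\{l>0:l+\theta(l)\le h\}\qquad(0<h\le1).
\]
Thus, at resolution $\de^h$, the curve looks straight along a length $\de^{\ell(h)}$. By (iv), the function $\ell$ is Lipschitz and
\begin{equation}\label{e:ell}
0\le\ell'\le\tfrac12\ \text{ a.e.},\qquad\ell(h)\ge ah.
\end{equation}
For $t\in\R$ and $h\in[0,1]$ put
\[
v(t,h)=(t+h,\,t+\ell(h),\,t),\qquad E(t,h)=2t+h+\ell(h)-\Psi(v(t,h)).
\]
The Lipschitz function $E$ measures the excess concentration of $\nu$ on these boxes. By (iii), $E(t,0)\le0$ for all $t$.

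Take a heavy pair in each $\Omega$. Along a subsequence its length is $L=\de^{n+o(1)}$ for some $n\in[0,1]$. The condition $L\kappa([u-L,u+L])\ge\de$ gives $\theta(l)\le1-n$ for $l<n$, so $n\le\ell(1)$. Heaviness gives $\Psi(1,n,0)\le n+\frac23+a-\eps$. By (i),
\begin{equation}\label{e:contra}
E(0,1)\ge1+n-\Psi(1,n,0)\ge\tfrac13-a+\eps.
\end{equation}
We will contradict this by showing that $E(0,1)\le\frac13-a$.

\subsection{Constraints at the curved scales}

Let $\cC$ be the set of $h\in(0,1)$ at which $\ell'(h)$ exists and is positive. Call $(t,h)\in\R\times\cC$ \emph{regular} if $\Psi$ is differentiable at $v(t,h)$. The points $v(t,h)$ form a null set in $\R^3$, so Rademacher's theorem does not produce regular points. Submodularity does.

\begin{lemma}\label{l:regular}
Almost every point of $\R\times\cC$ is regular.
\end{lemma}

\begin{proof}
For almost every $z$, the derivative $\partial_z\Psi(z,w',t')$ exists for all rational $w',t'$. Fix such a $z$. For real $w,t$ let
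\[
\zeta^+(w,t)=\inf_{w'<w,\ t'<t}\partial_z\Psi(z,w',t'),\qquad
\zeta^-(w,t)=\sup_{w'>w,\ t'>t}\partial_z\Psi(z,w',t'),
\]
with $w',t'$ rational. By (ii), as $(s,\tilde w,\tilde t)\to(0,w,t)$, all limit points of
\[
\frac{\Psi(z+s,\tilde w,\tilde t)-\Psi(z,\tilde w,\tilde t)}{s}
\]
lie in $[\zeta^-(w,t),\zeta^+(w,t)]$. When this interval is a single point, we say that $\Psi$ has a \emph{strong} $z$-derivative at $(z,w,t)$.

If one pair $(w,t)$ is strictly larger than another in both coordinates, their open intervals $(\zeta^-,\zeta^+)$ are disjoint. Along the curve $h\mapsto v(z-h,h)$ the first coordinate equals $z$ and the other two strictly decrease. So the strong $z$-derivative exists at all but countably many points of this curve.

For fixed $t$, the points $v(t,h)$ with $h\in\cC$ have the same third coordinate, and the other two strictly increase with $h$. So, for almost every $t$, the same argument gives a strong $t$-derivative at all but countably many of them. Also, $t\mapsto\Psi(v(t,h))$ is Lipschitz. By Fubini's theorem, for almost every $(t,h)\in\R\times\cC$, at $v=v(t,h)$ the function $\Psi$ has strong derivatives $\zeta$ in $z$ and $\varrho$ in $t$, and a derivative in the direction $(1,1,1)$. At such a point,
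\[
\Psi(v+(s_1,s_2,s_3))=\Psi(v+(0,s_2,0))+\zeta s_1+\varrho s_3+o(|s|).
\]
Taking $s_1=s_2=s_3$ shows that $\partial_w\Psi(v)$ exists. The same formula then gives differentiability.
\end{proof}

\begin{lemma}\label{l:laws}
Let $(t,h)$ be regular and write $\nabla\Psi(v(t,h))=(\zeta,\omega,\varrho)\in[0,1]^3$. Then:
\begin{enumerate}[(A)]
\item $\varrho=0$ or $\omega=1$;
\item $\omega\le\zeta$;
\item $\zeta=1$ or $(1-\ell'(h))(1-\omega)\ge\ell'(h)$.
\end{enumerate}
In particular, $\varrho\le\omega\le\zeta$.
\end{lemma}

\begin{proof}
Write $l=\ell(h)$ and $v=v(t,h)=(z,w,t)$. The function $\ell$ is the generalized inverse of $l\mapsto l+\theta(l)$. Since $h\in\cC$, it follows that $\theta$ is differentiable at $l$, with
\[
\theta(l)=h-l=z-w,\qquad\alpha:=\frac1{\theta'(l)}=\frac{\ell'(h)}{1-\ell'(h)}\in(0,1].
\]
Let $I'$ be the projection of $\Omega$ to $I$. If $u_0\in I'$ and $|u-u_0|\le\de^l$, then $|\phi'(u)-\phi'(u_0)|\le\de^{\theta(l)-o(1)}$, and
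\begin{equation}\label{e:change}
W_u=W_{u_0}+(u-u_0)r,\qquad Z_u=Z_{u_0}-(\phi'(u)-\phi'(u_0))W_{u_0}+er.
\end{equation}
Here $e=\phi(u)-\phi(u_0)-\phi'(u)(u-u_0)$, and by convexity $|e|\le\de^{h-o(1)}$.

\smallskip
\emph{Localization.} Fix a small $\tau>0$ and put $\Delta=\de^\tau$. Let $v^*$ be either $v$ or $(z,w,t+\tau)$. Split $I$ into intervals $U$ of length between $\de^l/2$ and $\de^l$. For each $U$ meeting $I'$, choose $u_0\in U\cap I'$ and tile $\R^3$ by translates $Q$ of $Q_{u_0}(0;v^*)$.

By \eqref{e:change}, the boxes $Q_u(0;v^*)$ with $u\in U$ agree up to dilation by $\de^{-o(1)}$. Let $Q^*$ be a concentric $\de^{-o(1)}$-dilate of $Q$ containing $Q_u(p;v^*)$ for all $p\in Q$ and $u\in U$. Since $\sum_{U,Q}\nu(Q^*)|U|\le\de^{-o(1)}|S|$, we can choose $U$ and $Q$ with
\[
(\nu\times\cL)(\Omega\cap(Q\times U))\ge\de^{o(1)}\nu(Q^*)|U|>0.
\]
Then $\nu(Q^*)=\de^{\Psi(v^*)+o(1)}$.

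We apply Lemma \ref{l:proj} twice. Each time, $\mu$ is an image of $\nu|_{Q^*}/\nu(Q^*)$, translated to lie near the origin; $\lambda$ is an image of $\cL|_{U\cap I'}/|U|$; and $G$ is the image of $\Omega\cap(Q\times U)$. The supports have radius $\de^{-o(1)}$, and $G$ has measure at least $\de^{o(1)}$. We let $\de\to0$ first and $\tau\to0$ afterwards. Errors of size $o(\tau)$ in exponents of $\de$ are therefore absorbed by the factors $\Delta^{\pm\eta}$ in that lemma.

\smallskip
\emph{Proof of} (A). Take $v^*=v$ and use the maps
\[
q\mapsto(\de^{-w}W_{u_0}(q),\ \de^{-t}r(q)),\qquad u\mapsto c=\de^{-l}(u-u_0).
\]
Then $\pi_c$ corresponds to $\de^{-w}W_u$, and $\lambda$ has bounded density. Let $(p,u)\in\Omega\cap(Q\times U)$ and $0\le s\le\tau$. By \eqref{e:change}, the preimage in $Q^*$ of the disc of radius $\de^s$ around the image of $p$ lies in a $\de^{-o(1)}$-dilate of $Q_u(p;z,w+s,t+s)$. So this disc has $\mu$-measure at most $\de^{(\omega+\varrho)s-o(\tau)}$.

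The preimage of the $\Delta$-strip for $\pi_c$ contains $Q_u(p;z,w+\tau,t)$. So the strip has $\mu$-measure at least $\de^{\omega\tau+o(\tau)}$. Lemma \ref{l:proj}, with $\beta=\omega$, $\beta'=\varrho$ and exponent $1$ for $\lambda$, gives (A).

\smallskip
\emph{Proof of} (B) \emph{and} (C). Take $v^*=(z,w,t+\tau)$ and use
\[
q\mapsto(\de^{-z}Z_{u_0}(q),\ \de^{-w}W_{u_0}(q)),\qquad u\mapsto c=-\de^{-\theta(l)}(\phi'(u)-\phi'(u_0)).
\]
On $Q^*$ the term $er$ in \eqref{e:change} varies by at most $\de^{z+\tau-o(1)}$. Hence, for $0\le s\le\tau$, the preimage of a $\de^s$-disc as above lies in a $\de^{-o(1)}$-dilate of $Q_u(p;z+s,w+s,t+\tau)$. The preimage of the $\Delta$-strip contains a $\de^{o(1)}$-dilate of $Q_u(p;z+\tau,w,t+\tau)$. So the disc has $\mu$-measure at most $\de^{(\zeta+\omega)s-o(\tau)}$, and the strip has $\mu$-measure at least $\de^{\zeta\tau+o(\tau)}$.

It remains to check the condition on $\lambda$. Let $A\subset U\cap I'$ be the preimage of an interval of radius $\de^s$. Then $\phi'$ varies by at most $2\de^{\theta(l)+s}$ on $A$. Choose a continuity point $l'=l+\alpha s-o(\tau)$ of $\theta$ with $\theta(l')<\theta(l)+s<2$. For $u\in I'$, \eqref{e:limit} gives
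\[
\kappa([u-\de^{l'},u+\de^{l'}])=\de^{\theta(l')+o(1)}>2\de^{\theta(l)+s}.
\]
So every point of $A$ is within $\de^{l'}$ of $\inf A$ or $\sup A$, and $|A|/|U|\le\de^{\alpha s-o(\tau)}$. Lemma \ref{l:proj}, with $\beta=\zeta$ and $\beta'=\omega$, now gives $\omega\le\zeta$, and also $\zeta=1$ or $1-\omega\ge\alpha$.
\end{proof}

\subsection{The growth of $E$, and the proof of the Main Lemma}\label{ss:growth}

Put
\[
m(h)=\sup_{t\in\R}E(t,h),\qquad g(h)=h-3\ell(h),\qquad\bar g(h)=\max_{0\le j\le h}g(j).
\]
These functions are Lipschitz, and $m(0)\le0$. We will prove that
\begin{equation}\label{e:goal}
m(h)\le\tfrac13\bar g(h)\qquad(0\le h\le1).
\end{equation}
By \eqref{e:ell} we have $\bar g(1)\le1-3a$, so this contradicts \eqref{e:contra}. Let
\[
X(h)=\max\Big(0,\ \max_{0\le j\le h}\big(m(j)-\tfrac13\bar g(j)\big)\Big).
\]
Then $X$ is Lipschitz and nondecreasing, and $X(0)=0$. We show that it grows neither on $\cC$ nor off $\cC$.

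We follow $E$ along the lines on which $t$ is constant, and along those on which $z=t+h$ is constant. Call $t$ \emph{good} if $(t,h)$ is regular for almost every $h\in\cC$. Call $z$ \emph{good} if $(z-h,h)$ is regular for almost every $h\in\cC$. By Lemma \ref{l:regular}, almost all $t$ and almost all $z$ are good. At a regular point,
\begin{align}
\partial_tE&=2-\zeta-\omega-\varrho,\label{e:dt}\\
\partial_hE&=(1-\zeta)+\ell'(1-\omega),\label{e:dh}\\
\tfrac{d}{dh}E(z-h,h)&=\varrho-(1-\ell')(1-\omega).\label{e:dz}
\end{align}
At an arbitrary point, let $\bar\varrho(t,h)\in[0,1]$ be the upper right derivative of $\Psi$ in its third variable at $v(t,h)$. By (ii), it is nonincreasing in $h$. By (i), for every $t$ and $z$ and almost every $h$,
\begin{equation}\label{e:crude}
\tfrac{d}{dh}E(t,h)\le1+\ell'(h),\qquad\tfrac{d}{dh}E(z-h,h)\le\bar\varrho(z-h,h)\le1.
\end{equation}
For the second bound, take the left derivative of
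\[
E(z-h,h)=2z-h+\ell(h)-\Psi(z,\,z-h+\ell(h),\,z-h).
\]
It is at most $-1+\ell'+(1-\ell')+\bar\varrho$.

\medskip
\noindent\textbf{Step 1.} \emph{If $h_0<h_1$, then $m(h_1)\le m(h_0)+|[h_0,h_1]\setminus\cC|$.}

Denote the right-hand side by $m^*$. Suppose that $t$ is good, $h\in[h_0,h_1]$ and $\bar\varrho(t,h)>0$. Then $\varrho>0$ at every regular $(t,h')$ with $h'<h$. By (A) and (B), $\omega=\zeta=1$ there, so $\partial_hE=0$ by \eqref{e:dh}. Almost everywhere off $\cC$ the derivative is at most $1$, by \eqref{e:crude}. Hence $E(t,h)\le m^*$.

Now fix any $z$. Let $h^*$ be the supremum of $h_0$ and of all $h\in[h_0,h_1]$ for which $t=z-h$ is good and $\bar\varrho(z-h,h)>0$. By continuity, $E(z-h^*,h^*)\le m^*$. By \eqref{e:crude}, $E(z-h,h)$ is nonincreasing on $[h^*,h_1]$. So $E(z-h_1,h_1)\le m^*$, as required.

\medskip
\noindent\textbf{Step 2.} \emph{Suppose that $z$ is good and that $(z-h_0,h_0)$ is regular with $\zeta<1$. Then}
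\begin{equation}\label{e:step2}
E(z-h_0,h_0)\le g(h_0)-\tfrac23\bar g(h_0)+X(h_0).
\end{equation}

For $h<h_0$, the point $v(z-h,h)$ has the same first coordinate as $v(z-h_0,h_0)$, and larger second and third coordinates. So if $(z-h,h)$ is regular, then $\zeta<1$ there too. Then $\omega<1$ by (B), and $\varrho=0$ by (A). By (C), \eqref{e:dz} and \eqref{e:ell},
\[
\tfrac{d}{dh}E(z-h,h)\le-\ell'(h)\le1-3\ell'(h)=g'(h).
\]
Almost everywhere off $\cC$ we have $g'=1$, so the derivative is at most $g'$ there as well, by \eqref{e:crude}. Choose $j\le h_0$ with $g(j)=\bar g(h_0)$, and integrate from $j$ to $h_0$:
\[
E(z-h_0,h_0)\le m(j)+g(h_0)-\bar g(h_0).
\]
Since $m(j)\le\frac13\bar g(h_0)+X(h_0)$, this proves \eqref{e:step2}.

\medskip
\noindent\textbf{Step 3.} \emph{For almost every $h_0\in\cC$ and all $h>h_0$,}
\begin{equation}\label{e:step3}
m(h)\le\tfrac13\bar g(h)+X(h_0)+2(\ell(h)-\ell(h_0)).
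\end{equation}

We may assume that $(s,h_0)$ is regular for almost every $s$. Let $\zeta(s)$ be the value of $\zeta$ at that point. Fix $t$, and put $d=\ell(h)-\ell(h_0)$. By (ii),
\[
\partial_z\Psi(s+h_0,\,t+\ell(h_0),\,t)\ge\zeta(s)\qquad\text{for almost every }s\ge t.
\]
Since $\Psi$ is nondecreasing in its second variable, it follows that
\begin{equation}\label{e:flat}
E(t,h)\le E(t,h_0)+d+\int_t^{t+h-h_0}(1-\zeta(s))\,ds.
\end{equation}
If the integral vanishes, then $E(t,h)\le m(h_0)+d$, which is at most the right-hand side of \eqref{e:step3}.

Otherwise, let $t'$ be the essential supremum of $\{s\in[t,t+h-h_0]:\zeta(s)<1\}$. By Step 2 and continuity, $E(t',h_0)$ is at most the right-hand side of \eqref{e:step2}. Since $\varrho\le\omega\le\zeta$, formula \eqref{e:dt} gives $3(1-\zeta)\le1+\partial_tE$. We integrate this over $[t,t']$ and insert it in \eqref{e:flat}:
\begin{align*}
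3E(t,h)&\le2E(t,h_0)+E(t',h_0)+(h-h_0)+3d\\
&\le\big(\tfrac23\bar g(h_0)+2X(h_0)\big)+\big(g(h_0)-\tfrac23\bar g(h_0)+X(h_0)\big)+(h-h_0)+3d\\
&=g(h)+3X(h_0)+6d.
\end{align*}
This proves \eqref{e:step3}.

\begin{proof}[Proof of Lemma \ref{l:main}]
As $\bar g$ is nondecreasing, Step 1 gives $X(h_1)-X(h_0)\le|[h_0,h_1]\setminus\cC|$. So $X'=0$ almost everywhere on $\cC$.

Let $0<h_1<h_2\le1$. Since $\ell(h_1)=\int_{\cC\cap[0,h_1]}\ell'>0$, there are $h_0\le h_1$ as in Step 3 with $\ell(h_0)$ arbitrarily close to $\ell(h_1)$. Step 3 and the monotonicity of $X$ then give
\[
X(h_2)-X(h_1)\le2(\ell(h_2)-\ell(h_1)).
\]
So $X'=0$ almost everywhere off $\cC$ too. Hence $X\equiv0$. This is \eqref{e:goal}, and it contradicts \eqref{e:contra}.
\end{proof}

\section{Maximal and dimension estimates}\label{s:estimates}

\subsection{A decomposition at each frequency}

We keep the notation from the start of Section \ref{s:main}, and put $\gamma(u)=(u,\phi(u))$. For a Borel function $g$ with $|g|\le1_S$, let $\sigma_g$ be the image of the measure $g(x)\,dx\,du$ on $S\times I$ under
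\[
(x,u)\mapsto x+r(x)\gamma(u).
\]
Fix a real radial Schwartz function $\chi$ with $\widehat\chi=1$ for $|\xi|\le1$ and $\widehat\chi=0$ for $|\xi|\ge2$. Put $\chi_\de=\de^{-2}\chi(\cdot/\de)$ and $\psi_\de=\chi_\de-\chi_{2\de}$.

\begin{prop}\label{p:split}
For every $\eps>0$ there is $\eta>0$ such that the following holds. If $\de\le1$ and $\phi$ is admissible at scale $\de$, then $\psi_\de*\sigma_g=b_\de+f_\de$, where
\[
\|b_\de\|_1\lesssim\de^\eta|S|,\qquad\|f_\de\|_2^2\lesssim\de^{2a-\frac13-3\eps}|S|,
\]
and $\widehat{f_\de}$ is supported in $1/(2\de)\le|\xi|\le2/\de$. The constants depend only on $a,K,\eps$.
\end{prop}

\begin{proof}
We may assume that $\de$ is small. Going from left to right, split $I$ into open intervals $J$ and their endpoints, so that
\[
|J|\,\kappa(J)\le\de\le|J|\,\kappa(\overline J).
\]
The last interval is only required to satisfy the first inequality. By \eqref{e:admissible}, all of them have length $\lesssim\de^a$. We put the contribution of the last interval into $b_\de$ and ignore it from now on. The others have length $\gtrsim\de$.

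Let $G_J$ be the set of $p$ such that $(p,u)$ fails to be heavy for a set of $u\in J$ of positive measure. Let $\sigma_J$ be the part of $\sigma_g$ coming from $u\in J$ and $(x,r(x))\in G_J$. By the Main Lemma, what we have discarded has total variation $\lesssim\de^\eta|S|$, and its contribution also goes into $b_\de$. Put $F_J=\psi_\de*\sigma_J$, so that $\|F_J\|_1\lesssim|J||S|$.

\smallskip
\emph{Size of $F_J$.} Suppose that the arc $x+r\gamma(J)$ with parameters $p\in G_J$ meets a disc $D$ of radius $\de$. Choose $u\in J$ with $(p,u)$ not heavy. The graph over $J$ is within $\de$ of its tangent at $u$. So if the arc with parameters $q$ also meets $D$, then
\[
|Z_u(q-p)|\le C_0\de,\qquad|W_u(q-p)|\le C_0|J|,
\]
for a constant $C_0=C_0(K)$. This is the constant we use in the definition of heavy pairs. Each such arc meets $D$ in a parameter set of length $O(\de)$. Taking $L=|J|$, we get $|\sigma_J|(D)\lesssim\de\cdot|J|\de^{2/3+a-\eps}$. Therefore
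\begin{equation}\label{e:Linfty}
\|F_J\|_\infty\lesssim|J|\,\de^{a-\frac13-\eps}\lesssim\de^{2a-\frac13-\eps}.
\end{equation}

\emph{Smoothing along $J$.} Let $c_J$ be the value of $\phi'$ at the midpoint of $J$, and $e_J=(1,c_J)$. If $u$ and $u+s/r$ both lie in $J$, then
\[
|r\gamma(u+s/r)-r\gamma(u)-se_J|\le|s|\de/|J|.
\]
Since $\|\nabla\psi_\de\|_1\lesssim1/\de$, a shift of the variable $u$ gives $\|F_J-F_J(\cdot-se_J)\|_1\lesssim|s||S|$. Fix a nonnegative Schwartz function $k$ on $\R$, of integral $1$, with $\widehat k$ supported in $[-1,1]$. Put
\[
\tilde F_J=\int F_J(\cdot-\de^\eps|J|se_J)\,k(s)\,ds,\qquad f_\de=\sum_J\tilde F_J.
\]
Then $\sum_J\|F_J-\tilde F_J\|_1\lesssim\de^\eps|S|$. This is the last contribution to $b_\de$; we decrease $\eta$ if necessary.

\smallskip
\emph{Orthogonality.} The Fourier transform of $\tilde F_J$ is supported where $|\xi|\approx1/\de$ and $|\xi_1+c_J\xi_2|\le\de^{-\eps}/|J|$. Consider the intervals with $L\le|J|<2L$. If $J<J'<J''$ are three of them, then $c_{J''}-c_J\ge\kappa(\overline{J'})\ge\de/(2L)$. As also $|c_J|\le K$, each $\xi$ lies in $O(\de^{-\eps})$ of their Fourier supports. There are $O(\log(1/\de))$ dyadic values of $L$. By Plancherel's theorem and \eqref{e:Linfty},
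\[
\|f_\de\|_2^2\lesssim\de^{-2\eps}\sum_J\|F_J\|_1\|F_J\|_\infty\lesssim\de^{2a-\frac13-3\eps}|S|.\qedhere
\]
\end{proof}

\subsection{Proofs of the positive results}

Let $\Gamma$ have decay $a$. Replacing $a$ by $\min(a,\frac13)$ does not affect our claims. We can cover $\Gamma$ by finitely many arcs, each of which becomes a graph $\gamma(I)$ as above after a rotation and a dilation of the plane. By Lemma \ref{l:decay}, for a suitable $K$ these graphs are admissible at every scale. Arc length on them is comparable to $du$. So it is enough to work with one such graph.

\begin{proof}[Proof of the first part of Theorem \ref{t:maximal}]
Since $a>\frac16$, Proposition \ref{p:split} gives $\|b_\de\|_1+\|f_\de\|_2^2\lesssim\de^c|S|$ for some $c\in(0,1)$. The function $F=\psi_\de*\sigma_g$ also satisfies $\|F\|_1\lesssim|S|$ and $\|F\|_\infty\lesssim\de^{-2}$. Let $1<q<1+c/4$. Splitting the plane according to which of $|b_\de|$ and $|f_\de|$ is larger, and using H\"older's inequality, we get
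\[
\|F\|_q^q\lesssim\de^{-2(q-1)}\|b_\de\|_1+\|F\|_1^{2-q}\|f_\de\|_2^{2(q-1)}\lesssim\de^{c(q-1)}|S|.
\]
Fix a Borel function $r$ on a unit square. The last estimate holds for all subsets $S$ of the square, so it is a restricted type bound for the linear map $g\mapsto\psi_\de*\sigma_g$. Marcinkiewicz interpolation between two such exponents shows that this map has $L^q$ norm $\lesssim\de^{c'}$, with $c'=c'(q)>0$.

Its adjoint is $f\mapsto A_{r(x)}(\psi_\de*f)(x)$, where $A_rf(x)=\int_If(x+r\gamma(u))\,du$. The bound is uniform in $r(\cdot)$ and in the square, and the kernel decays rapidly beyond distance $O(1)$. Summing over unit squares gives, for the dual exponent $p>2$,
\begin{equation}\label{e:local}
\Big\|\sup_{1\le r\le2}|A_r(\psi_\de*f)|\Big\|_p\lesssim\de^{c'}\|f\|_p.
\end{equation}

The passage to all radii is the usual one. For $r\in[2^k,2^{k+1}]$ write $f=\chi_{2^k}*f+\sum_{j\ge1}\psi_{2^{k-j}}*f$. The averages of the first term are dominated by the Hardy--Littlewood maximal function. Let $\Pi_i$ be a smooth Littlewood--Paley projection whose symbol is $1$ on the support of $\widehat{\psi_{2^i}}$. Rescaling \eqref{e:local}, and using $p\ge2$, we get for each $j$
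\[
\sum_k\Big\|\sup_{2^k\le r\le2^{k+1}}|A_r(\psi_{2^{k-j}}*f)|\Big\|_p^p\lesssim2^{-c'jp}\sum_k\|\Pi_{k-j}f\|_p^p\lesssim2^{-c'jp}\|f\|_p^p.
\]
Taking $p$-th roots and summing over $j$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dimension}(a),(b)]
We may enlarge $B$ to a $G_\de$ set with the same dimension and outer measure. Then $\{(x,r):x+r\Gamma\subset B\}$ is a $G_\de$ set. After a dilation, the Jankov--von Neumann selection theorem provides a Borel subset $S$ of a unit square with $|S|>0$, and a Borel function $r:S\to[1,2]$, such that $x+r(x)\gamma(I)\subset B$ for $x\in S$. So $\sigma=\sigma_{1_S}$ is a nonzero positive measure carried by $B$.

Summing Proposition \ref{p:split} over dyadic $\de$, with $\eps$ small, shows that
\[
\sigma=b+f,\qquad b\in L^1,\quad f\in H^{-t},
\]
for any given $t>\frac16-a$. If $a>\frac16$ we can take $t=0$. Then $\sigma$ is absolutely continuous, which proves (b).

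For (a), let $0<s<\min(2,\frac53+2a)$ and $t=1-\frac s2$. Then $t\in(0,1)$ and $t>\frac16-a$. Take a compact set $Y\subset B$ with $\sigma(Y)>0$, and suppose that $\mathcal H^s(Y)=0$. Cover $Y$ by finitely many discs of radii $\rho_i$, with $\sum\rho_i^s$ arbitrarily small. Let $\Phi_i$ be standard bumps, equal to $1$ on these discs and supported on their doubles, and let $\Phi=\max_i\Phi_i$. Since $|\Phi(y)-\Phi(y')|^2\le\sum_i|\Phi_i(y)-\Phi_i(y')|^2$, we have
\[
\|\Phi\|_{H^t}^2\lesssim\sum_i\rho_i^{2-2t}=\sum_i\rho_i^s.
\]
Therefore
\[
\sigma(Y)\le\int\Phi\,d\sigma\le\int_{\{\Phi\ne0\}}|b|+\|\Phi\|_{H^t}\|f\|_{H^{-t}}
\]
is arbitrarily small, a contradiction. So $\hdim B\ge s$.
\end{proof}

\begin{proof}[Proof of the first part of Theorem \ref{t:polygons}]
We may assume that $\de$ is small and dyadic. Any arc of $P$ of length $s\ge4K/N$ has turning $\gtrsim s$. So, after a dilation by a factor depending on $K$ and an increase of $K$, an arc of $P$ is a graph $\gamma(I)$ that is admissible at every scale in $[\de,1]$.

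By compactness there is a Borel function $r$ on $S=[0,1]^2$ with $x+r(x)\gamma(I)\subset B_\de$. The probability measure $\sigma=\sigma_{1_S}$ is carried by $B_\de$, so $\int_{B_{A\de}}\chi_\de*\sigma\ge\frac12$ for a large constant $A$. For a dyadic $\de_1>\de$, write $\chi_\de=\chi_{\de_1}+\sum_{\de\le\de'<\de_1}\psi_{\de'}$. Proposition \ref{p:split} gives
\[
1\lesssim\de_1^{-2}|B_{A\de}|+\de_1^\eta+\de^{a-\frac16-2\eps}|B_{A\de}|^{1/2}.
\]
Choose $\de_1$ to be a small constant, so that the middle term can be absorbed. Since $|B_{A\de}|\lesssim|B_\de|$ and $\eps$ is arbitrary, the result follows.
\end{proof}

\section{Constructions}\label{s:constructions}

\subsection{Polygons with small integer normals}

We need polygons with many sides whose equations have small integer coefficients. We get them by inscribing polygonal lines in parabolas.

\begin{lemma}\label{l:fractions}
For $N\ge2$ there are rationals $0=u_0<u_1<\dots<u_N=1$ with $|u_i-i/N|\le1/(4N)$, whose denominators $q_i$ satisfy $\sum q_i^2\lesssim N^2\log N$.
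\end{lemma}

\begin{proof}
Choose each $u_i$ with the least possible denominator, so that $q_i\le N$. Let $1\le Q\le N$ be an integer. By Dirichlet's theorem there is a fraction $p/q$ with $q\le Q$ and $|i/N-p/q|\le1/(qQ)$. If $q_i>Q$, then necessarily $q<4N/Q$. So the number of such $i$ is
\[
\lesssim\sum_{q<4N/Q}q\Big(\frac N{qQ}+1\Big)\lesssim\frac{N^2}{Q^2}.
\]
Now sum over dyadic $Q$.
\end{proof}

Let $P$ be a convex polygon with rational vertices and exterior angles at least $\alpha$, where $0<\alpha\le1$. Let $\beta\in(0,\alpha/8]$ be rational. For a side $[A,A']$, let $V$ be its outer normal of length $|A'-A|$. Replace this side by the polygonal line through the points
\[
A+u_i(A'-A)+\beta u_i(1-u_i)V\qquad(0\le i\le N).
\]
Doing this for all sides gives a polygon with rational vertices, which we denote by $P[\beta,N]$.

\begin{lemma}\label{l:refine}
The polygon $P[\beta,N]$ is convex, and has the following properties.
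\begin{enumerate}[(i)]
\item A side of $P$ of length $s$ is replaced by sides with lengths in $[s/(2N),3s/N]$, lying within $\beta s$ of it.
\item All exterior angles are at least $\beta/(2N)$. Those at the vertices of $P$ have decreased by at most $2\beta$.
\item Each side lies on a line $\{y:n\cdot y=l\}$ with $n\in\Z^2\setminus\{0\}$ and $l\in\Z$. The sum of $|n|$ over all sides is at most $C(P,\beta)N^2\log N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $y=A+u(A'-A)+\beta vV$. Then $u$ and $v$ are affine functions of $y$ with rational coefficients. The $i$-th new side lies on the line
\[
v=(1-u_i-u_{i+1})u+u_iu_{i+1}.
\]
Relative to $[A,A']$, its slope is $\beta(1-u_i-u_{i+1})\in[-\beta,\beta]$, and consecutive slopes decrease by at least $\beta/N$. This gives (i), (ii) and convexity. Clearing denominators gives $|n|\le C(P,\beta)q_iq_{i+1}$, so (iii) follows from Lemma \ref{l:fractions}.
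\end{proof}

The other ingredient is the choice of center. Let $y_*=(2^{1/3},4^{1/3})$.

\begin{lemma}\label{l:lattice}
For $0<\de\le\rho\le1$ there is a positive integer $R\lesssim\rho^{-1/3}\de^{-2/3}$ with the following property. For every $x\in\R^2$, every interval of length $\rho$ contains some $r\in R^{-1}\Z$ with $\dist(x-ry_*,R^{-1}\Z^2)\le\de$.
\end{lemma}

\begin{proof}
Taking norms in $\Q(2^{1/3})$ gives $\dist(n\cdot y_*,\Z)\gtrsim|n|^{-2}$ for all nonzero $n\in\Z^2$. By the transference principle \cite[Chapter V]{Cassels}, any $M$ consecutive integer multiples of $y_*$ are $O(M^{-1/2})$-dense in $\R^2/\Z^2$. Apply this with $M=\lfloor\rho R\rfloor$ to the point $Rx$. We get $r$ in the given interval with
\[
\dist(x-ry_*,R^{-1}\Z^2)\lesssim R^{-1}(\rho R)^{-1/2}.
\]
It suffices to take $R=\lceil C\rho^{-1/3}\de^{-2/3}\rceil$ with $C$ large.
\end{proof}

Let $P$ be a polygon whose sides lie on integer lines $\{n\cdot y=l\}$, and put
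\[
\Lambda(P,R)=\overline{B(0,20)}\cap\bigcup_{\text{sides}}\{y:n\cdot y\in R^{-1}\Z\}.
\]
This is a union of $O(R\sum|n|)$ segments. If $x$ and $r$ are as in Lemma \ref{l:lattice}, then $x+r(P-y_*)$ is within $\de$ of $y_0+rP$ for some $y_0\in R^{-1}\Z^2$. The sides of $y_0+rP$ lie on the lines $n\cdot y=n\cdot y_0+rl\in R^{-1}\Z$. All the polygons below lie in $B(y_*,5)$, so for $x\in[0,1]^2$ and such $r\in[1,2]$,
\begin{equation}\label{e:lines}
x+r(P-y_*)\text{ lies within distance $\de$ of }\Lambda(P,R).
\end{equation}

From now on, $P_0$ is the boundary of $[0,3]^2$, $\alpha_0=1$ and $\beta_0=\frac18$.

\begin{proof}[Proof of the second part of Theorem \ref{t:polygons}]
Let $P=P_0[\beta_0,N]$. By Lemma \ref{l:refine}, $P-y_*$ is $N$-round. Take $R\lesssim\de^{-2/3}$ from Lemma \ref{l:lattice} with $\rho=1$, and let $B$ be the closed $\de$-neighborhood of $\Lambda(P,R)$. By \eqref{e:lines} it contains the required copies, and $|B_\de|\lesssim\de RN^2\log N\lesssim N^2\de^{1/3}\log N$.
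\end{proof}

\subsection{Curves with prescribed decay}

Fix $a\in(0,\frac16]$, and let $\de_0=\frac12$. We define $P_k=P_{k-1}[\beta_{k-1},N_k]$ inductively. Let $s_k$ be the length of the longest side of $P_k$. For $k\ge1$ put
\[
\alpha_k=\frac{\beta_{k-1}}{2N_k},\qquad\de_k=s_k^{1/a},
\]
and choose a rational $\beta_k\in[\frac12s_k^{1/a-1},s_k^{1/a-1}]$. By Lemma \ref{l:refine}, the exterior angles of $P_k$ are at least $\alpha_k$, and
\begin{equation}\label{e:sk}
s_kN_k\le3s_{k-1}.
\end{equation}
Since $1/a-1>1$, we can take $N_k$ so large that
\[
\beta_k\le\frac{\alpha_k}8,\qquad s_k\le\frac{s_{k-1}}2,\qquad\de_k\le\frac{\de_{k-1}}2,\qquad\frac{C(P_{k-1},\beta_{k-1})}{\de_{k-1}}\le\de_k^{-1/k}.
\]
The first inequality allows the construction to continue, and implies $\beta_k\le\beta_{k-1}/2$. The regions bounded by the $P_k$ increase. Let $\Gamma$ be the boundary of their union. It is a convex curve, and lies within $\sum_{j\ge k}\beta_js_j\le2\de_k$ of $P_k$ for $k\ge1$.

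\begin{lemma}
The curve $\Gamma$ has decay $a$.
\end{lemma}

\begin{proof}
The later steps reduce an exterior angle of $P_k$ by at most $2\sum_{j\ge k}\beta_j\le\alpha_k/2$. So every vertex of $P_k$ is a corner of $\Gamma$, with exterior angle at least $\alpha_k/2$. Between consecutive vertices, the tangent of $\Gamma$ makes an angle at most $2\beta_k$ with the side of $P_k$. So this arc of $\Gamma$ has length at most $2s_k$.

Take an arc of length $s$ with $8s_{k+1}\le s<8s_k$, where $k\ge1$. It contains $\gtrsim s/s_{k+1}$ vertices of $P_{k+1}$ in its interior. By \eqref{e:sk}, its turning is
\[
\gtrsim\frac s{s_{k+1}}\cdot\frac{\beta_k}{N_{k+1}}\gtrsim\frac{s\beta_k}{s_k}\gtrsim s\,s_k^{1/a-2}\gtrsim s^{1/a-1}.
\]
Longer arcs affect only the constant. Now apply Lemma \ref{l:decay}.
\end{proof}

\begin{proof}[Proof of the converse parts of Theorems \ref{t:maximal} and \ref{t:dimension}]
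We use the curve $\Gamma-y_*$. Let $R_k$ be given by Lemma \ref{l:lattice} with $\de=\de_k$ and $\rho=\de_{k-1}$. Let $B^k$ be the closed $20\de_k$-neighborhood of $\Lambda(P_k,R_k)$, and let $B=\bigcap_{k\ge1}B^k$. This is a compact set.

Given $x\in[0,1]^2$, start from $r_0=1$ and use Lemma \ref{l:lattice} to choose $r_k\in[r_{k-1},r_{k-1}+\de_{k-1}]$ for each $k$. These numbers converge to some $r\in[1,2]$, with $|r-r_k|\le2\de_k$. By \eqref{e:lines}, $x+r(\Gamma-y_*)\subset B^k$ for every $k$. So $B$ contains a copy centered at $x$.

We have $R_k\le\de_k^{-2/3-o(1)}$, and $N_k\lesssim\de_k^{-a}$ by \eqref{e:sk}. By Lemma \ref{l:refine}(iii), the number of discs of radius $\de_k$ needed to cover $B^k$ is
\[
\lesssim\de_k^{-1}R_k\,C(P_{k-1},\beta_{k-1})N_k^2\log N_k\le\de_k^{-\frac53-2a-o(1)}.
\]
Hence $\hdim B\le\frac53+2a$, and equality holds by Theorem \ref{t:dimension}(a).

If $a<\frac16$, then $B$ is null. So for every $p<\infty$ there are continuous functions $f\ge1_B$ with arbitrarily small $L^p$ norm. For all of them, $M_{\Gamma-y_*}f$ is at least the length of $\Gamma$ on $[0,1]^2$. Thus the maximal operator is unbounded on $L^p$.
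\end{proof}

\section{Concluding remarks and open questions}\label{s:remarks}

At the endpoint $a=\frac16$, Theorem \ref{t:dimension} gives full dimension, but we do not know whether $B$ must have positive measure. The logarithm in Lemma \ref{l:fractions} suggests that finer scales of decay matter there.

The exponent $\eta$ in the Main Lemma comes from a compactness argument, so our proof gives no explicit value of $p_0$ in Theorem \ref{t:maximal}. It is natural to ask for the best $p_0$ as a function of $a$, and whether it stays bounded as $a\downarrow\frac16$.

The same questions make sense for convex hypersurfaces in $\R^d$, where decay greater than $\frac12$ suffices by \cite{RdF}. In the plane, the flat pieces of a curve at a given resolution are described by the single function $\ell$. In higher dimensions their shape and orientation can change from scale to scale, and we do not know the critical decay.

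\end{document}
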